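\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{assump}[subsection]{Assumption}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
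\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Stringy cohomology]{Stringy cohomology of log terminal varieties and their crepant resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex quasi-projective variety with log terminal singularities. We attach to $X$ a canonical family of graded mixed Hodge structures over an algebraic torus, together with versions with supports and localization sequences. We show that it computes Batyrev's stringy $E$-function and the constructible function underlying the stringy Chern class. We also show that the Chen-Ruan cohomology of every projective crepant resolution of $X$ by a Deligne-Mumford stack is canonically isomorphic to the generic member of this family.
\end{abstract}

\maketitle

\section{Introduction}
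Let $X$ be a complex quasi-projective variety of dimension $n$ with log terminal singularities. Motivic integration attaches to $X$ the stringy $E$-function $E_{st}(X)$ of Batyrev \cite{b}, and a constructible function $\Phi_X$ whose MacPherson class is the stringy Chern class $c_{str}(X)$ \cite{dflnu}. When $X$ is the coarse moduli space of a K-equivalent smooth Deligne-Mumford stack, these invariants come from a cohomology theory. Yasuda \cite{ya} showed that $E_{st}(X)$ is computed by Chen-Ruan cohomology. Tseng \cite{ts} showed that $\Phi_X$ is the pushforward of the function $1$ on the coarse inertia space, so that $\Phi_X(x)$ is the dimension of Chen-Ruan cohomology with supports at $x$. Most log terminal varieties have no such stack. The problem of finding a cohomology theory of $X$ behind its stringy invariants goes back to Batyrev and Dais \cite{bd}.

The expected answer is a {\em family} of spaces which interpolates between the cohomologies of the different crepant resolutions. See \cite{bm} and \cite{bo}, where such families are built for Calabi-Yau hypersurfaces in toric varieties. In general the spaces cannot be pure, since stringy Hodge numbers can be negative \cite{su}. The closest general result is due to Huang, Satriano and Usatine \cite{hsu}, who obtain mixed Hodge structures computing $E_{st}(X)$ from a crepant resolution of $X$ by an Artin stack. These are invariants of the stack, for which there are infinitely many choices.

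In this paper we construct the expected family for every $X$. It consists of finitely generated modules $H^{k,\nu}_{st}(X)$ over a Laurent polynomial ring $\Lambda$, with compatible mixed Hodge structures. Here $k\in\ZZ$ and $\nu\in\QQ\cap[0,1)$, and the degree is $k+2\nu$. If $K_X$ is Cartier, only $\nu=0$ occurs. Our first result, Theorem \ref{main}, says that these modules are intrinsic to $X$, that they have versions with supports and localization sequences, and that their generic Hodge numbers satisfy
$$\sum(-1)^k\,h^{p,q}\big(H^{k,\nu}_{st}(X)\big)\,u^{p+\nu}v^{q+\nu}=(uv)^nE_{st}(X;u^{-1},v^{-1}).$$
For projective $X$ the right side equals $E_{st}(X;u,v)$, by Batyrev's duality. Cohomology with supports at a point gives $\Phi_X$ (Corollary \ref{phi}).

Our second result, Theorem \ref{crepant}, concerns a projective crepant resolution $\Y\to X$ by a variety or a Deligne-Mumford stack. We define a canonical map from the Chen-Ruan cohomology of $\Y$ to the stringy cohomology of $X$, and show that it gives an isomorphism
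$$H^{k,\nu}_{CR}(\Y)\otimes\FF\ \simeq\ H^{k,\nu}_{st}(X)\otimes_\Lambda\FF$$
over the fraction field $\FF$ of $\Lambda$. Each $\Y$ appears as a limit of the family at infinity in the torus $\Spec\Lambda$. Thus the numerical equalities of the McKay correspondence come from isomorphisms with one object, and this object exists whether or not $X$ has a crepant resolution.

The idea is as follows. Motivic integration cuts the arc space into pieces which do not depend on the resolution. The way they are glued does depend on it, because a family of arcs which converges on one resolution can acquire a rational curve on another. We allow such degenerations, and record the class $\beta$ of the curve by a monomial $Q^\beta\in\Lambda$. This does not produce a space. It does produce specialization maps for algebraic cycles, which by the work of Suslin and Voevodsky suffice to define a motive. No virtual classes are needed.

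The model for this is Floer theory, as used in birational geometry by McLean \cite{mc} and McLean-Ritter \cite{mr}. Algebraic versions of Floer theory were given by Arkhipov and Kapranov \cite{ak} for toric varieties, and by Budur \cite{bu}, who uses collisions of formal loops, for smooth affine varieties. We take the factorization of loop spaces from \cite{kv} and the use of Newton's method from \cite{dr}. See also \cite{cmi} for a categorical treatment of motivic integration.

\section{Preliminaries}
All fields and valuation rings contain $\CC$, and all cycles have rational coefficients. The letter $R$ denotes a discrete valuation ring with fraction field $K$ and residue field $\kappa$.

\begin{assump}\label{assumption}
$X$ is a quasi-projective variety of dimension $n\geq1$ with log terminal singularities, and $\pi:Z\to X$ is a projective resolution on which every divisor over $X$ of discrepancy zero appears.
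\end{assump}

We call divisors of discrepancy zero {\em crepant}. They include the prime divisors of $X$. Only finitely many are exceptional (\cite{km}, Proposition 2.36), so $Z$ exists. Put $D=K_{Z/X}$, and write $Z$ as the blowup of an ideal $\fa\subset\sO_X$. For a nonzero ideal $\fb\subset\sO_X$ put $E_\fb=\sum_{B}\ord_B(\fb)B$, summed over the prime divisors of $Z$. Then $-E_\fa$ is $\pi$-ample, and its support contains all exceptional divisors.

Let $N^1$ be the group of divisors on $Z$ modulo numerical equivalence over $X$, and let $N=\mathrm{Hom}(N^1,\ZZ)$. Let $\Lambda=\QQ[N]$, with basis $\{Q^\beta\}$, and let $\FF$ be its fraction field.

A scheme or Deligne-Mumford stack $S$ is {\em placid} if it is the limit of a tower $(S_m)$ of finite type whose transition maps are torsors under vector bundles. Finitely presented locally closed substacks of $S$ are again placid. A {\em cylinder} is the inverse image of a constructible subset of some $S_m$. A {\em stable point} is the generic point of an irreducible closed cylinder, and a {\em cycle} is a finite combination of stable points.

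For $S$ defined over $\CC$, taking the special fiber of the closure defines the {\em ordinary specialization} $\sigma$, from cycles on $S_K$ to cycles on $S_\kappa$. It is computed at a finite level, so it commutes with smooth pullback, proper pushforward, products and extension of $R$ (\cite{fu}, Section 20.3). Let $x$ be a generic point, without automorphisms, of the special fiber of the closure $\sC$ of a stable point. The {\em branches} of $\sC$ at $x$ are the completions $\sO$ of the discrete valuation rings of the function field of $\sC$ centered at $x$. The multiplicity of $x$ is
\begin{equation}\label{mult}
\sum_{\sO}e(\sO/R)\,[\kappa(\sO):\kappa(x)],
\end{equation}
where $e$ denotes the ramification index.

\begin{lemma}\label{formal}
Let $\phi:S'\to S$ be a morphism of placid stacks over $\CC$. Let $x$ be a stable point of $S_\kappa$ with a single preimage $x'$, and suppose that $\phi$ identifies the deformations of $x'$ and of $x$ over Artin local rings. Let $y$ be a stable point of $S_K$. Then the multiplicity of $x$ in $\sigma(y)$ is the sum of the multiplicities of $x'$ in $\sigma(y')$, where $y'$ runs through the generic points of $\phi^{-1}(y)$ whose closure contains $x'$.
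\end{lemma}
\begin{proof}
Choose $m$ so that $x$ and $y$ come from $S_m$, and $m'$ so that $S'\to S_m$ factors through $S'_{m'}$. The maps $S'\to S'_{m'}$ and $S\to S_m$ are formally smooth. So the hypothesis gives the infinitesimal lifting criterion for $S'_{m'}\to S_m$ at the image of $x'$. This map is therefore smooth near that point, and $\sigma$ commutes with smooth pullback.
\end{proof}

A {\em model} of $X$ is a smooth separated Deligne-Mumford stack $\Y$, with trivial stabilizers in codimension one, whose coarse space $Y$ is projective and birational over $X$. A twisted arc is a representable morphism $[\Spec K[[s]]/\mu_r]\to\Y$. We put $t=s^r$ and measure orders of vanishing in $t$. Twisted arcs form a placid stack $\J\Y$, a tower over the inertia stack $I\Y=\coprod_i\Y_i$; see \cite{ya}. For a stable point $y$ lying over $\Y_i$, put
$$A(y)=\codim y+\age(\Y_i)+\ord_yK_{\Y/X}.$$

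\begin{lemma}\label{change}
The stable points of $\J\Y$ over any field, their residue fields, and the function $A$ do not depend on the model. For every nonzero ideal or effective divisor $G$ on a model, there is $\epsilon>0$ such that $A(y)\geq\epsilon\ord_yG$ for all $y$.
\end{lemma}
\begin{proof}
Given two models, choose a nonzero ideal on $X$ outside whose zero set both equal $X$. The twisted arcs of order at most $M$ along this ideal, on either model, map bijectively on geometric points onto the same set of arcs of $X$ \cite{ya}. So the residue fields agree. Since constructible topologies are compact and Hausdorff, cylinders correspond to cylinders. By the change of variables formula (\cite{dl}, \cite{ya}), the number $\codim+\age+\ord K_{\Y/X}$ is the same for corresponding cylinders on which the last two terms are constant. A point is stable exactly when the codimensions of the cylinders containing it are bounded, and then their maximum is its codimension. This proves the first assertion.

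For the second, compute on a log resolution with divisors $E_j$ and discrepancies $a_j>-1$. There $A(y)\geq\sum(a_j+1)\ord_yE_j$.
\end{proof}

We next recall loop spaces. Let $U\subset Z$ be a dense affine open set disjoint from $E_\fa$, with an \'etale map $u=(u_1,\dots,u_n):U\to\A^n$. Put
$$\Omega=du_1\wedge\dots\wedge du_n,\qquad \Theta=\pi^*\dv_X\Omega.$$
Choose finitely many generators $f_l$ of $\sO(U)$, including the $u_i$. For a monic polynomial $q(t)$ over a ring, let $O_q$ be the $q$-adic completion of the polynomial ring in $t$. Let $\sL^P_qU$ be the scheme of homomorphisms $\gamma:\sO(U)\to O_q[1/q]$ such that $q^P\gamma(f_l)\in O_q$ for all $l$. We let $q$ vary over an affine base of finite type. Increasing $P$ gives finitely presented closed embeddings, and we omit $P$ when it only needs to be large. Where $q_1$ and $q_2$ are coprime we have
\begin{equation}\label{factor}
\sL_{q_1q_2}^PU=\sL_{q_1}^PU\times\sL_{q_2}^PU.
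\end{equation}

\begin{lemma}\label{loops}
For $m\gg0$ the group $(q^mO_q)^n$ acts freely on $\sL^P_qU$ by translating $\gamma(u)$, with a quotient of finite type. Thus $\sL^P_qU$ is placid. For a stable point $y$, let $\delta(y)$ be the dimension of the closure of its image in this quotient, minus $nm\deg q$, for $m\gg0$. An arc $y$ of $Z$ with generic point in $U$ is stable in $\J Z$ if and only if it is stable in $\sL_tU$, and then
\begin{equation}\label{delta}
\delta(y)=-A(y)-\ord_y\Theta.
\end{equation}
\end{lemma}
\begin{proof}
The vector fields $\partial/\partial u_i$ are regular on $U$, and the degree of $\partial^\lambda f_l$ in the generators grows at most linearly in $|\lambda|$. So for $m\gg0$ and $a\in(q^mO_q)^n$, Taylor's formula $f\mapsto\sum_\lambda a^\lambda\gamma(\partial^\lambda f)/\lambda!$ converges and defines the action. A slice is given by requiring the $q^P\gamma(u_i)$ to be polynomials of degree less than $(m+P)\deg q$.

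Let $z$ be the vector of generators other than the $u_i$. Since $u$ is \'etale, there is a vector of polynomials $g(u,z)$ vanishing on $U$ such that $\partial g/\partial z$ is the identity on $U$. Start from a sufficiently long truncation of $\gamma(z)$, of length independent of $\gamma$. Then the iteration $z\mapsto z-g(\gamma(u),z)$ converges $q$-adically to $\gamma(z)$. Hence on the slice all coefficients of $\gamma$ are polynomials in finitely many of them, and the slice is of finite type.

Finally let $w$ be \'etale coordinates on $Z$ at the center of $y$, and let $e=\ord_y(D+\Theta)$, the order of $\det(\partial u/\partial w)$ along $y$. By Hensel's lemma, for $m\gg0$ the orbit of $y$ is, in the coordinates $w$, a coset of the lattice $(\partial w/\partial u)(y)\cdot(t^mO_t)^n$. This lattice has colength $nm-e$. Stability in either sense means that $y$ is generic in such an orbit, and then $\codim y=(nm-e)-(\delta(y)+nm)$.
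\end{proof}

From now on, all spaces of arcs and loops are multiplied by an affine space $\A^c$, which we omit from the notation. A stable point of $S\times\A^c$ is a point of $\A^c$ together with a stable point of $S$ over its residue field. So the preceding results still hold if the codimension in $\A^c$ is added to $A$ and subtracted from $\delta$.

\section{Specialization of arcs}
Fix a finite affine cover $\{X_\alpha\}$ of $X$. Take $U$ as above, so small that $\pi(U)\subset\bigcap X_\alpha$ and the components of $Z\setminus U$ generate $N^1$.

Let $d=(d_B)$ be nonnegative integers indexed by the crepant components $B$ of $Z\setminus U$. Put $d!=\prod d_B!$, and put $d(G)=\sum d_B\ord_BG$ for a divisor $G$ supported off $U$. Make a list $B_1,\dots,B_{|d|}$ in which $B$ occurs $d_B$ times, and let
$$q=t\prod_j(t-\varepsilon_j),\qquad\varepsilon\in\A^{|d|}.$$
For a stable arc $y$ over $K$, let $y\boxtimes\vartheta_d$ be the stable point of $(\sL_qU)_K$ defined, using (\ref{factor}), as follows. The $\varepsilon_j$ are generic, the germ at $t=0$ is $y$, and the germ at $t=\varepsilon_j$ is the generic arc centered on $B_j$. That arc has $A=1$ and its position has one parameter. So by (\ref{delta}),
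\begin{equation}\label{dimension}
\delta(y\boxtimes\vartheta_d)=-A(y)-\ord_y\Theta-d(\Theta).
\end{equation}
The fiber of $\sL_qU$ over $\varepsilon=0$ is $\sL_tU$, with the same function $\delta$. Let $\spe_d(y)$ be the part of the cycle $\sigma(y\boxtimes\vartheta_d)$ that lies in this fiber.

\begin{lemma}\label{splitting}
For $I\subset\{1,\dots,|d|\}$ let $d_I$ count the $B_j$ with $j\in I$. Then
$$\sigma(y\boxtimes\vartheta_d)=\sum_I\spe_{d_I}(y)\boxtimes\vartheta_{d-d_I},$$
where the summand of $I$ is placed over $\{\varepsilon_j=0,\ j\in I\}$.
\end{lemma}
\begin{proof}
Consider the components of the left side on which $\varepsilon_j$ vanishes exactly for $j\in I$. They lie over the open set where $t\prod_{j\in I}(t-\varepsilon_j)$ is coprime to $\prod_{j\notin I}(t-\varepsilon_j)$. There, by (\ref{factor}), $y\boxtimes\vartheta_d$ is the product of $y\boxtimes\vartheta_{d_I}$ with a cycle defined over $\CC$. The latter is its own specialization.
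\end{proof}

Call $(y,d)$ {\em admissible} if the centers on $X$ of $y$ and of all the $B_j$ lie in a single $X_\alpha$. A {\em term} is a triple $(y,d,x)$ such that $(y,d)$ is admissible and $x$ occurs in $\spe_d(y)$.

Suppose that $x$ occurs in $\spe_d(y)$, and let $\sO$ be a branch at $x$ of the closure of $y\boxtimes\vartheta_d$. Since $\sO$ is complete and the $\varepsilon_j$ lie in its maximal ideal, we have $O_q=\sO[[t]]$. We obtain a map
$$\gamma:\Spec\sO[[t]][1/q]\to U,$$
which we call a {\em wedge}. Its special fiber is $x$, and its germs along $t=0$ and $t=\varepsilon_j$ are as prescribed above. The pair $(y,d)$ is admissible if and only if $\gamma$ extends to a morphism $\Spec\sO[[t]]\to X$. Indeed, a function on $X_\alpha$ can only have poles along $q=0$, and a local scheme over $X$ maps into some $X_\alpha$. In particular, in a term $x$ is an arc of $X$, and hence of $Z$.

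\begin{lemma}\label{terms}
Let $(y,d,x)$ be a term.
\begin{enumerate}
\item If an ideal $\fb\subset\sO_X$ has no zeros on $U$, then $\ord_x\fb\geq\ord_y\fb+d(E_\fb)$. Equality holds if and only if one, or equivalently every, wedge of the term lifts to the blowup of $\fb$.
\item There is a unique $\beta\in N$ such that, for all $G$ supported off $U$,
\begin{equation}\label{beta}
G\cdot\beta=d(G)+\ord_yG-\ord_xG.
\end{equation}
It is the class of an effective curve, and is zero if the wedge lifts to $Z$.
\item $A(x)=A(y)$.
\item $|d|$ is bounded in terms of $A(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The pullback of $\fb$ to $\sO[[t]]$ is $t^{\ord_y\fb}\prod(t-\varepsilon_j)^{\ord_{B_j}\fb}$ times an ideal of finite colength. The wedge lifts exactly when this ideal is the unit ideal. Restricting to the special fiber gives (1).

Blow up $\Spec\sO[[t]]$ at closed points until $\gamma$ becomes a morphism to $Z$. Let $\beta$ be the class of the image of the exceptional part of the special fiber. The degree of $\gamma^*G$ is $\ord_yG+d(G)$ on the generic fiber and $\ord_xG+G\cdot\beta$ on the special fiber. This gives (2).

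Since $\Theta\cdot\beta=0$ and $\sigma$ preserves $\delta$, part (3) follows from (\ref{delta}), (\ref{dimension}) and (\ref{beta}).

By (3) and Lemma \ref{change}, the orders of $x$ along the components of $Z\setminus U$ are bounded. As $-E_\fa\cdot\beta\leq\ord_xE_\fa$, there are finitely many possible $\beta$. Now (\ref{beta}) bounds $d$.
\end{proof}

We define the {\em stringy specialization} of $y$ to be the finite sum
$$\spe(y)=\sum_{\text{terms }(y,d,x)}\frac{\mathrm{mult}_x\,\spe_d(y)}{d!}\;Q^\beta x,$$
and extend it $\Lambda$-linearly. It commutes with extension of $R$.

\begin{proposition}\label{independent}
The map $\spe$ does not depend on $U$ or on the cover $\{X_\alpha\}$.
\end{proposition}
\begin{proof}
Admissibility was characterized by wedges, so the cover is irrelevant. It is enough to compare $U$ with $U'=U\setminus\{f=0\}$, and we may take $f$ to be one of the generators. The components of $U\setminus U'$ are crepant. We claim that for each stable arc $x$ and each $d$,
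\begin{equation}\label{adding}
\mathrm{mult}_x\,\spe_d^U(y)=\sum_{d'}\frac{1}{d'!}\,\mathrm{mult}_x\,\spe^{U'}_{d+d'}(y),
\end{equation}
where $d'$ is indexed by these components. This suffices. Indeed, whether a wedge extends to $X$ can be tested along the points counted by $d$, and $\beta$ is determined by divisors supported off $U$.

Let $S=\sL^P_qU$, and let $e$ be the order of $q^P\gamma(f)$ at $x$. Let $S'$ be the scheme of triples $(\varepsilon,p,\gamma)$, where $p$ is monic of degree $e$ and $\gamma\in\sL^P_{qp}U$ satisfies
$$q^P\gamma(f_l)\in O_{qp}\ \text{ for all }l,\qquad q^P\gamma(f)\in p\,O_{qp}^\times.$$
It is placid, and restriction to $O_q$ gives $\phi:S'\to S$. The only point over $x$ is $x'=(0,t^e,x)$. For a deformation of $x'$ over an Artin ring we have $O_{qp}=O_q=O_t$, and $p$ is the Weierstrass polynomial of $q^P\gamma(f)$. So Lemma \ref{formal} applies.

On the fiber of $\phi$ over $y\boxtimes\vartheta_d$ we have $p=p_0p_1$. Here $p_0$ is the known divisor of $q^P\gamma(f)$ along $q=0$, and $p_1$ is coprime to $q$. The fiber consists of such $p_1$ together with a point $\gamma_1\in U(O_{p_1})$ for which $\gamma_1(f)$ is $p_1$ times a unit. In the smooth placid scheme of all pairs $(p_1,\gamma_1)$, this is an open part of the zero set of $\deg p_1$ functions. On the other hand, the locus where $p_1$ has exactly $l$ distinct roots, and $\gamma_1(f)$ vanishes at each of them, has pure codimension $(\deg p_1-l)+l$. So each component of the fiber is a component of one of these loci. At its generic point the roots $\eta_i$ are generic, the germ at $\eta_i$ is the generic arc centered on a component $B'_i$ of $\{f=0\}$, and
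\begin{equation}\label{roots}
p=p_0\prod_i(t-\eta_i)^{\ord_{B'_i}f}.
\end{equation}
Thus the components are indexed by the $d'$ for which (\ref{roots}) has degree $e$. No other $d'$ contributes to (\ref{adding}), because the degree of $\gamma^*\dv f$ is the same on both fibers of a wedge.

Given such a $d'$, let $S''$ be the base change of $S'$ along the finite map $(\varepsilon,\eta)\mapsto(\varepsilon,p)$ defined by (\ref{roots}). Then $S''$ is a finitely presented closed subscheme of $\sL_{q\prod(t-\eta_i)}U'$, and it contains $y\boxtimes\vartheta_{d+d'}$. This point maps with degree $d'!$ onto the component indexed by $d'$. The only point over $x'$ is $x$. Since $\sigma$ commutes with finite pushforward, (\ref{adding}) follows.
\end{proof}

In particular, by Lemma \ref{terms}(1), the function $\ord\fb$ does not decrease under $\spe$, for any nonzero ideal $\fb\subset\sO_X$. The next result says that $\spe$ contains the ordinary specialization of arcs on each model.

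\begin{proposition}\label{compare}
Let $\Y$ be a model whose coarse space is the blowup $Y$ of an ideal $\fb$ with no zeros on $U$. Let $y$ and $x$ be stable arcs over $K$ and $\kappa$, with the same order along every non-crepant prime divisor of $\Y$. Then the multiplicity of $x$ in the ordinary specialization of $y$ on $\J\Y$ is
$$\sum_d\frac1{d!}\,\mathrm{mult}_x\,\spe_d(y),$$
summed over the terms $(y,d,x)$ whose wedges lift to $Y$ and whose $B_j$ are all divisors on $Y$.
\end{proposition}
\begin{proof}
Both numbers vanish unless $A(x)=A(y)$, which we now assume. The set $U$ is an affine open subscheme of $\Y$, so its complement is a reduced divisor $\partial\Y$. Let $r$ be the order of the twisted arc $x$, and write $\ord_x\partial\Y=e+a/r$ with $e\in\ZZ$ and $0\leq a<r$.

Let $S'$ be the stack of pairs $(p,\gamma)$ of the following kind. The polynomial $p(t)$ is monic of degree $e$, and $\gamma$ is a representable map to $\Y$ from the formal neighborhood of $tp=0$ in $[\A^1_s/\mu_r]$, with $\gamma^*\partial\Y=\dv(s^ap)$. Maps from the finite neighborhoods form Deligne-Mumford stacks of finite type \cite{ol}. These are torsors under vector bundles over one another, because $\Y$ is smooth. So $S'$ is placid.

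We apply the proof of (\ref{adding}) to $S'\to\J\Y$. Weierstrass preparation again gives the hypothesis of Lemma \ref{formal}. The count of codimensions is unchanged, since it takes place away from $t=0$. We find that the multiplicity of $x$ in $\sigma(y)$ is $\sum_d\mu_d/d!$. Here $d$ is indexed by the components of $\partial\Y$, and $\mu_d$ is the multiplicity of $x$ in the special fiber of the closure $\tilde\sC_d$ of $y\boxtimes\vartheta_d$, in the stack $S''$ obtained by ordering the roots.

Suppose that $x\in\tilde\sC_d$. Then $\ord_xB\geq\ord_yB+d_B$ on $\Y$ for each component $B$ of $\partial\Y$. The sums over $B$ are equal, so
\begin{equation}\label{honest}
\ord_xB=\ord_yB+d_B.
\end{equation}
Hence only crepant $B$ occur. The pair $(y,d)$ is admissible, because the centers of $y$ and of the $B_j$ specialize to that of $x$.

Functions on $U$ have poles of bounded order along $\partial\Y$, so there is a morphism $S''\to\sL_qU$. It is injective on geometric points. It maps $\tilde\sC_d$ birationally to the closure $\sC_d$ of $y\boxtimes\vartheta_d$. By (\ref{dimension}) and (\ref{honest}) we have $\delta(x)=\delta(y\boxtimes\vartheta_d)$. So $x$ is a generic point of the special fiber of $\sC_d$, and by injectivity also of that of $\tilde\sC_d$. By (\ref{honest}) and Lemma \ref{terms}(1), the wedges lift to $Y$.

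By (\ref{mult}), it remains to prove a converse: every branch $\sO$ of $\sC_d$ at $x$, for a term as in the statement, is a branch of $\tilde\sC_d$. The wedge $\Spec\sO[[t]]\to Y$ lifts to $\Y$ away from $t=0$, since $\Y=Y$ on $U$ and at the generic points of the $B_j$. Put $t=s^{r'}$, where $r'$ is the order of $y$. Then the wedge also lifts at the generic point of $s=0$. By the purity lemma (\cite{av}, Lemma 2.4.1), a lift on the punctured spectrum of the regular two-dimensional ring $\sO[[s]]$ extends uniquely. So we get a map $[\Spec\sO[[s]]/\mu_{r'}]\to\Y$. The kernel of the map on stabilizers is locally constant along $s=0$, so this map is representable and $r'=r$. This is an $\sO$-point of $\tilde\sC_d$ centered at $x$, as required.
\end{proof}

\section{Stringy cohomology}
Fix $\nu\in\QQ\cap[0,1)$. Let $\fc$ be the product of $\fa$ with a nonzero ideal, and for an integer $M$ put
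$$W_M=\{\ord\fc\leq M\}\times N\ \subset\ \J Z\times N.$$
Consider the subsets of $W_M$ whose slices over the $\beta\in N$ are cylinders, only finitely many of them distinct. Such a subset is {\em closed} if, whenever it contains $(y,\beta)$ and $Q^{\beta'}x$ occurs in $\spe(y)$, it contains $(x,\beta+\beta')$ provided that this pair lies in $W_M$. A {\em window} is a difference of two closed subsets.

For a window $W$, let $Z_W(K)$ be the $\QQ$-vector space with basis the $Q^\beta y$, where $y$ is a stable point over $K$ with $(y,\beta)\in W$ and $A(y)=c+\nu$. Recall that $y$ has a component in $\A^c$. By discarding the terms outside $W$ we get a map $\spe:Z_W(K)\to Z_W(\kappa)$.

For a scheme $T$ of finite type, let $\sF_W(T)$ be the space of families $\alpha_\tau\in Z_W(\kappa(\tau))$, indexed by the points $\tau\in T$, which are compatible with $\spe$ along every map $\Spec R\to T$. Such a family is determined by its values at the generic points. This imitates the definition of relative cycles in \cite{sv}. Rational cycles satisfy descent for field extensions, and a map $\Spec R\to T$ lifts to any $h$-cover after extending $R$. Hence $\sF_W$ is an $h$-sheaf. In particular it has transfers, and it defines a motive $M(W)$ in Voevodsky's category with rational coefficients \cite{v}.

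\begin{proposition}\label{triangle}
If $W'$ is the intersection of a window $W$ with a closed subset, there is a distinguished triangle
$$M(W')\to M(W)\to M(W\setminus W')\to M(W')[1].$$
\end{proposition}
\begin{proof}
Clearly $\sF_{W'}$ is the kernel of $\sF_W\to\sF_{W\setminus W'}$. By \cite{v}, Theorem 4.1.2, a presheaf with transfers has zero motive if each of its sections vanishes after a proper birational base change. So it is enough to prove the following: for $T$ integral, each $\alpha\in Z_W(\CC(T))$ extends to a section of $\sF_W$ over a proper birational $T'\to T$. We may assume that $\alpha=Q^\beta y$.

Let $C$ be the bound of Lemma \ref{terms}(4) for $A=c+\nu$. Consider the $d$ with $(y,d)$ admissible and $|d|\leq2C$. Each $y\boxtimes\vartheta_d$ comes from a scheme of finite type. By \cite{rg} we can choose $T'$ so that the closures of these finitely many points are flat over $T'$. For $\tau\in T'$ let $y_{\tau,d}$ be the part over $\varepsilon=0$ of the fiber of the closure at $\tau$.

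This fiber can be computed along any discrete valuation ring that joins the generic point of $T'$ to $\tau$. So it has the form given in Lemma \ref{splitting}, with $y_{\tau,d_I}$ in place of $\spe_{d_I}(y)$. Now let $\Spec R\to T'$ join $\tau$ to $\tau'$. By flatness the fiber at $\tau$ specializes to the fiber at $\tau'$. Taking the parts over $\varepsilon=0$, we get
$$\frac{y_{\tau',d}}{d!}=\sum_{d'+d''=d}\frac{\spe_{d''}(y_{\tau,d'})}{d'!\,d''!}.$$

For a term $(y,d',x)$, the pair $(x,d'')$ is admissible if and only if $(y,d'+d'')$ is. This is because a wedge maps into $X_\alpha$ exactly when the center of $x$ lies in $X_\alpha$. Also the classes (\ref{beta}) add up. So the sums $\sum_dy_{\tau,d}/d!$, with each point weighted by its monomial, are compatible with $\spe$. Finally multiply by $Q^\beta$ and discard the terms outside $W$. This preserves compatibility, since a sequence of specializations that leaves a window cannot return to it.
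\end{proof}

We use the covariant Hodge realization of motives. It is monoidal, commutes with direct sums, and sends the motive with compact supports $M^c(V)$ of a variety $V$ to its Borel-Moore homology; see \cite{tu}. For $c\gg0$ we define the ind-mixed Hodge structure
$$\HH^k(W)=H_{2c-k}(M(W))(-c).$$
For a locally closed cylinder $C\subset\J Z$ with image $C_m$ in the space of $m$-jets, put
$$H^k_C=H^{BM}_{2n(m+1)-k}(C_m)(-n(m+1)),\qquad m\gg0.$$
It has weights at least $k$, and it vanishes for $k<2\codim C$.

\begin{lemma}\label{strata}
Every window has a finite filtration by closed subsets, such that the motives of the successive differences are direct sums of motives $M(C\times\{\beta\})$. Here $C$ is a locally closed cylinder on which $\ord\fc$ and $e=\ord D$ are constant. If $e-\nu\notin\ZZ$ this motive is zero, and otherwise
$$\HH^k(C\times\{\beta\})=H^{k-2(e-\nu)}_C(\nu-e).$$
The groups $\HH^k(W)$ are canonically independent of $c\gg0$.
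\end{lemma}
\begin{proof}
Filter by $\ord\fc$. A term that preserves $\ord\fc$ preserves $\ord\fa$. By Lemma \ref{terms} its wedges lift to $Z$, and $\beta=0$ and $d(E_\fa)=0$. So it preserves the order along each exceptional divisor. The same holds for an ordinary specialization on $\J Z$ that preserves $\ord\fc$. By Proposition \ref{compare}, on a level set of $\ord\fc$ the map $\spe$ is the ordinary specialization. A cylinder which is stable under ordinary specializations is closed. This gives the filtration.

It also shows that $\sF_{C\times\{\beta\}}$ is the colimit over $m$ of the sheaves of relative cycles \cite{sv} on $C_m\times\A^c$ of dimension $\rho=n(m+1)+e-\nu$. The motive of such a sheaf is $\underline{\mathrm{Hom}}(\QQ(\rho)[2\rho],M^c(C_m\times\A^c))$, by \cite{v}, Proposition 4.2.8. The maps $C_{m+1}\to C_m$ are affine bundles of rank $n$. So for $c\gg0$, homotopy invariance and cancellation identify this motive with $M^c(C_m)(c-\rho)[2c-2\rho]$, independently of $m$. This gives the formula.

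The sheaf of relative zero-cycles on $\A^1$ has motive $\QQ(1)[2]$. The external product with it commutes with $\spe$ and changes $c$ to $c+1$. The resulting map of motives is an isomorphism for each $C\times\{\beta\}$, hence for every window by Proposition \ref{triangle}.
\end{proof}

Let $S\subset X$ be closed. Wedges extend to $X$, so the arcs centered in $S$ form a closed subset $W_{M,S}$ of $W_M$. By Lemmas \ref{change} and \ref{strata}, a window on which $\ord\fc$ is sufficiently large has $\HH^k=\HH^{k+1}=0$. So we may define the {\em stringy cohomology with supports in $S$} by
$$H^{k,\nu}_{st,S}(X)=\HH^k(W_{M,S}),\qquad M\gg0.$$
For $S=X$ we write $H^{k,\nu}_{st}(X)$. For the same reason the definition is independent of $\fc$, as one sees by intersecting the sets $W_M$ for two choices. The ring $\Lambda$ acts through translations of $N$. We write $h^{p,q}$ for the rank over $\Lambda\otimes\CC$ of the graded piece of type $(p,q)$.

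Recall from \cite{b} the stringy $E$-function. On a log resolution $f$ with exceptional divisors $E_j$, discrepancies $a_j$ and open strata $E_J^\circ$, it is the case $S=X$ of
$$E_{st}(X,S;u,v)=\sum_JE(E_J^\circ\cap f^{-1}S;u,v)\prod_{j\in J}\frac{uv-1}{(uv)^{a_j+1}-1}.$$

\begin{theorem}\label{main}
Let $X$ and $Z$ be as in Assumption \ref{assumption}, and let $S\subset X$ be closed.
\begin{enumerate}
\item $H^{k,\nu}_{st,S}(X)$ is a finitely generated $\Lambda$-module. It has weights at least $k$, and it vanishes for $k<0$.
\item It is intrinsic to $X$, in the following sense. For a further projective resolution $Z'\to Z$, the ring $\Lambda'$ is a Laurent polynomial ring over $\Lambda$, and the module defined by $Z'$ is canonically $H^{k,\nu}_{st,S}(X)\otimes_\Lambda\Lambda'$. These identifications are transitive.
\item After extending scalars to $\Lambda$ in the third term, there is a long exact sequence
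$$\cdots\to H^{k,\nu}_{st,S}(X)\to H^{k,\nu}_{st}(X)\to H^{k,\nu}_{st}(X\setminus S)\to H^{k+1,\nu}_{st,S}(X)\to\cdots.$$
\item As power series,
$$\sum_{k,\nu,p,q}(-1)^kh^{p,q}\big(H^{k,\nu}_{st,S}(X)\big)u^{p+\nu}v^{q+\nu}=(uv)^nE_{st}(X,S;u^{-1},v^{-1}).$$
\end{enumerate}
\end{theorem}
\begin{proof}
The filtration of $W_{M,S}$ in Lemma \ref{strata} is invariant under $N$. The cohomology of its pieces is a finite sum of free modules $H_C^{k-2(e-\nu)}(\nu-e)\otimes\Lambda$, and $\codim C+e\geq0$. This gives (1).

A piece $C$ contributes $(uv)^{n(m+1)+e}E(C_m;u^{-1},v^{-1})$ to the sum in (4). By the bound on weights, each coefficient of this sum is stable for $M\gg0$. On the other hand, $\sum_CE(C_m;u,v)(uv)^{-nm-e}$ is the motivic integral that equals $E_{st}(X,S;u,v)$ \cite{b}. This proves (4).

A wedge whose special fiber is centered in $X\setminus S$ lies in $X\setminus S$. So the window $W_M\setminus W_{M,S}$ computes the cohomology of $X\setminus S$, with scalars extended along the inclusion of its lattice of curves in $N$. Thus (3) follows from Proposition \ref{triangle}.

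For (2), let $f:Z'\to Z$ be the morphism. By Proposition \ref{independent} we may use the same $U$ for both resolutions. The stable arcs, the function $A$, the crepant divisors and the cycles $\spe_d(y)$ are then the same, and only the monomials change. Let $f^*:N\to N'$ be the split injection dual to $f_*$. Define $g(y)\in N'$ by
$$G\cdot g(y)=\ord_y(G-f^*f_*G).$$
By (\ref{beta}), the classes of a term on $Z'$ and on $Z$ satisfy $\beta'=f^*\beta+g(y)-g(x)$. Hence $y\mapsto Q^{-g(y)}y$ intertwines the two specialization maps over $\Lambda'$. It induces the required isomorphism of sheaves. Transitivity follows from the formula for $g$.
\end{proof}

Any two resolutions are dominated by a third, so (2) compares all choices of $Z$. If $X$ is smooth we may take $Z=X$ and $\fc=\sO_X$, and Lemma \ref{strata} gives ordinary cohomology with supports.

By \cite{dflnu} we have $\Phi_X(x)=E_{st}(X,\{x\};1,1)$. This gives the following extension to all log terminal varieties of the description of $\Phi_X$ in \cite{ts}.

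\begin{corollary}\label{phi}
The Hodge-Deligne series of $H^{*,*}_{st,\{x\}}(X)$ is a rational function of $u$, $v$ and a root of $uv$, and its value at $u=v=1$ is $\Phi_X(x)$. Thus $c_{str}(X)$ is the MacPherson class of the regularized local Euler characteristic of stringy cohomology.
\end{corollary}

\begin{remark}
Let $X$ be the affine cone over a smooth quadric, with $n\geq4$ even, and let $Z$ be the blowup of the vertex. The link is a rational homology sphere. The arcs of contact order $j\geq0$ contribute $\Lambda(-(n-1)j)$ in degree $2(n-1)j$, and $\Lambda(-(n-1)j-n)$ in degree $2(n-1)j+2n-1$. A differential preserves weights and $n-1$ does not divide $n$, so all differentials vanish. Thus $H^{*,0}_{st}(X)$ is the sum of these contributions. It is mixed and of infinite total rank.
\end{remark}

\section{Crepant resolutions}
We first construct classes in stringy cohomology. In the next statement $y$ has no component in $\A^c$.

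\begin{proposition}\label{classes}
Let $y$ be a stable point of $\J Z$ over $\CC$, with $A(y)=\nu+j$ and $j\in\ZZ$. Let $V$ be a smooth variety, projective over $X$, with a dominant map $\Spec\kappa(y)\to V$ that lifts the center of $y$ on $X$. Then there are canonical morphisms
$$\iota_{y,V}:H^{k-2j}_S(V)(-j)\to H^{k,\nu}_{st,S}(X),$$
where the left side has supports over $S$. They are compatible with the localization sequences, and with pullback along morphisms of such varieties $V$.
\end{proposition}
\begin{proof}
Let $\sG(T)$ be the group of equidimensional relative zero-cycles on $\A^{c-j}$ over $V\times T$. By the duality theorem (\cite{fv}, Theorem 7.4), $\sG$ has the same motive as the sheaf of relative cycles of dimension $\dim V$ on $V\times\A^{c-j}$. So the functor defining $\HH^k$ sends it to $H^{k-2j}(V)(-j)$.

Let $\alpha\in\sG(T)$ and $\tau\in T$. Pull $\alpha$ back to the point $y\otimes\kappa(\tau)$ and multiply by $\A^j$. This gives a cycle $\alpha_\tau$ with $A=c+\nu$. We claim that these cycles form a section of $\sF_{W_M}$, for $M\geq\ord_y\fc$.

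Let $\Spec R\to T$ join $\tau$ to $\tau'$, and let $(y,d)$ be admissible. Let $\sC$ be the closure over $\CC$ of $y\boxtimes\vartheta_d$, at a high finite level. By admissibility, evaluation at $t=0$ is a morphism $\sC\to X$. Hence the closure $\Gamma$ of the graph of $\sC\dashrightarrow V$ is proper and birational over $\sC$.

Pull $\alpha$ back to $\Gamma_R$. Its support is quasi-finite over $\Gamma_R$, so every component of the specialization of its generic fiber dominates $\Gamma_\kappa$. This specialization can therefore be computed at the generic point of $\Gamma_\kappa$, where it is the pullback of $\alpha$ at $\tau'$, by the definition of a relative cycle. Pushing forward to $\sC$ gives
$$\sigma(\alpha_\tau\boxtimes\vartheta_d)=\alpha_{\tau'}\boxtimes\vartheta_d.$$
Thus $\spe_d(\alpha_\tau)=0$ for $d\neq0$, and $\spe_0(\alpha_\tau)=\alpha_{\tau'}$, with class $\beta=0$ by (\ref{beta}). This proves the claim.

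The map $\sG\to\sF_{W_M}$ commutes with pullback in $V$, with the passage from $c$ to $c+1$, and with restriction to $X\setminus S$. It defines $\iota_{y,V}$ for $S=X$. Passing to the fibers of the restriction maps defines it for all $S$.
\end{proof}

\begin{assump}\label{crepant_assumption}
Let $X$ be as in Assumption \ref{assumption}. In addition, $\Y$ is a model of $X$ with $K_{\Y/X}=0$.
\end{assump}

Let $y_i$ be the generic point of the component of $\J\Y$ over $\Y_i$, so that $A(y_i)=\age(\Y_i)$. Put $j_i=\age(\Y_i)-\nu$. In our indexing the Chen-Ruan cohomology is
$$H^{k,\nu}_{CR,S}(\Y)=\bigoplus_{i:\ j_i\in\ZZ}H^{k-2j_i}_S(\Y_i,\QQ)(-j_i).$$
Let $V_i$ be a projective resolution of the coarse space of $\Y_i$. Pulling back to $V_i$ and applying $\iota_{y_i,V_i}$, we obtain a map
$$\iota_\Y:H^{k,\nu}_{CR,S}(\Y)\to H^{k,\nu}_{st,S}(X).$$
It is independent of the $V_i$, by Proposition \ref{classes}.

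\begin{theorem}\label{crepant}
Let $\Y$ be as in Assumption \ref{crepant_assumption}. For every closed $S\subset X$, the map $\iota_\Y$ induces an isomorphism
$$H^{k,\nu}_{CR,S}(\Y)\otimes_\QQ\FF\ \simeq\ H^{k,\nu}_{st,S}(X)\otimes_\Lambda\FF.$$
\end{theorem}
\begin{proof}
By the five lemma we may assume that $S=X$. Write the coarse space $Y$ as the blowup of an ideal $\fb$. Take $\fc=\fa\fb$, and take $U$ disjoint from its zeros. We first identify the arcs of $\Y$ inside $W_M$, and then let the parameters tend to infinity in a direction determined by $\Y$.

Every prime divisor of $\Y$ is crepant, so it appears on $Z$. For a divisor $G$ on $Z$ let $G^\Y$ be its pushforward to $\Y$, and put
$$G\cdot b(y)=\ord_yG^\Y-\ord_yG.$$
This is the order of $y$ along a $\QQ$-divisor on a common resolution of $Y$ and $Z$. That divisor is exceptional over $Y$ and lies over the zeros of $\fc$. It vanishes when $G$ is numerically trivial over $X$, by the negativity lemma (\cite{km}, Lemma 3.39). So $b(y)\in N\otimes\QQ$, and $b$ takes finitely many values on $\{\ord\fc\leq M\}$. The class of $b(y)$ modulo $N$ is given by the action of $\mu_r$ on the line bundles $\sO(G^\Y)$. Hence it depends only on the component $\Y_i$ over which $y$ lies.

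Let $\Delta$ be the sum of the prime divisors of $Z$ that are contracted on $Y$. Put
$$L=\Delta-E_\fb,\qquad\varphi(y,\beta)=L\cdot(\beta-b(y)).$$
By (\ref{beta}), a term $(y,d,x)$ increases $\varphi$ by
$$d(\Delta)+\big(\ord_x\fb-\ord_y\fb-d(E_\fb)\big).$$
By Lemma \ref{terms}(1) this is nonnegative, and it vanishes exactly for the terms in Proposition \ref{compare}. By (\ref{beta}) and (\ref{honest}), these terms have class $b(x)-b(y)$.

Let $C_i$ be the open set $\{\ord\fc\leq M\}$ in the component of $\J\Y$ over $\Y_i$. Define a {\em cell} of type $i$ to be a nonempty set of the form
$$\{(y,\beta):\ y\in C_i,\ \beta-b(y)=\beta_0\},\qquad\beta_0\in N\otimes\QQ.$$
Each cell projects bijectively onto $C_i$, and $N$ permutes the cells of type $i$ simply transitively. We have shown that the sets $\{\varphi\geq a\}$ are closed, and that each level set of $\varphi$ is a disjoint union of cells with no specializations between them. By Proposition \ref{compare}, on each cell $\spe$ is the ordinary specialization on $C_i$.

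The arcs in $C_i$ have no automorphisms, since their generic points avoid the zeros of $\fc$. By quasi-compactness, $C_i$ is therefore a smooth scheme at all high finite levels. The computation in Lemma \ref{strata} shows that a cell of type $i$ has $\HH^k=H^{k-2j_i}(C_i)(-j_i)$ if $j_i\in\ZZ$, and has zero motive otherwise. By Lemma \ref{change} the codimension of the complement of $C_i$ tends to infinity with $M$. So for $M\gg0$, pullback identifies $H^*(\Y_i)$ with $H^*(C_i)$ in degrees at most $k+1$. We only use these degrees.

The map of sheaves defining $Q^\beta\iota_{y_i,V_i}$ takes values in the closed set $\{\varphi\geq\varphi(y_i,\beta)\}$. Consider its projection to the cell containing $(y_i,\beta)$. At a finite level, let $\Gamma$ be a resolution of the graph of $C_i\dashrightarrow V_i$. On cycles, the projection is pullback from $V_i$ to $\Gamma$, followed by pushforward along the proper birational map $\Gamma\to C_i$. By the projection formula, its restriction to $H^*(\Y_i)$ is the pullback to $C_i$, which is an isomorphism.

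If $L\cdot N=0$, then $\varphi$ takes finitely many values on $W_M$. Induction on the filtration by $\varphi$ shows that $\iota_\Y\otimes\Lambda$ is already an isomorphism. Otherwise choose $\beta_1\in N$ with $\ell=L\cdot\beta_1$ positive and minimal. Put
$$\varpi=Q^{\beta_1},\qquad\Lambda_0=\QQ[L^\perp],\qquad W^+=\{\varphi\geq0\},\qquad W^0=\{0\leq\varphi<\ell\}.$$
The ring $\Lambda_0[\varpi]$ acts on $\sF_{W^+}$, and inverting $\varpi$ gives $\sF_{W_M}$. The module $\HH^k(W^+)$ is finitely generated. Indeed, filtering by $\ord\fc$ and then by $-L\cdot b(y)$ gives finitely many pieces, each with free cohomology of finite rank. Proposition \ref{triangle} gives an exact sequence
\begin{equation}\label{limit}
\HH^{k-1}(W^+)\to\HH^{k-1}(W^0)\to\HH^k(W^+)\xrightarrow{\ \varpi\ }\HH^k(W^+)\to\HH^k(W^0).
\end{equation}

For each $i$ choose $\beta^{(i)}\in N$ with $(y_i,\beta^{(i)})\in W^0$, and multiply the $i$-th summand of $\iota_\Y$ by $Q^{\beta^{(i)}}$. This gives a map
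$$\iota^+:H^{k,\nu}_{CR}(\Y)\otimes\Lambda_0[\varpi]\to\HH^k(W^+).$$
The window $W^0$ contains exactly one $L^\perp$-orbit of cells of each type. By induction on the finitely many values of $\varphi$ on $W^0$, the induced map $H^{k,\nu}_{CR}(\Y)\otimes\Lambda_0\to\HH^k(W^0)$ is an isomorphism. The same holds in degree $k-1$. So by (\ref{limit}), $\varpi$ is injective on $\HH^k(W^+)$, and $\iota^+$ is an isomorphism modulo $\varpi$.

Localize at the prime ideal $(\varpi)$. Then $\iota^+$ becomes a map between free modules of finite rank over a discrete valuation ring, and it is an isomorphism modulo the maximal ideal. Hence it is an isomorphism. The fraction field of this ring is $\FF$, and the theorem follows.
\end{proof}

The proof shows how the family interpolates. When $L\cdot N\neq0$, it extends to the partial compactification $\Spec\Lambda_0[\varpi]$ of the torus, and its fiber along $\varpi=0$ is the Chen-Ruan cohomology of $\Y$.

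\begin{corollary}
Let $\Y$ and $\Y'$ be as in Assumption \ref{crepant_assumption}. There is a canonical isomorphism
$$H^{k,\nu}_{CR,S}(\Y)\otimes\FF\ \simeq\ H^{k,\nu}_{CR,S}(\Y')\otimes\FF.$$
It respects mixed Hodge structures and localization sequences, and these isomorphisms are transitive in $\Y$.
\end{corollary}
\begin{proof}
Take $\iota_{\Y'}^{-1}\circ\iota_\Y$.
\end{proof}

\begin{remark}
We have constructed the additive theory only. We have not defined a product on $H^{*,*}_{st}(X)$, compared the variables $Q^\beta$ with those of Gromov-Witten theory, or determined the locus in $\Spec\Lambda$ where $\iota_\Y$ fails to be an isomorphism.
\end{remark}

\begin{thebibliography}{99}
\bibitem{av} D. Abramovich and A. Vistoli, Compactifying the space of stable maps, {\em J. Amer. Math. Soc.} 15 (2002), 27--75.

\bibitem{ak} S. Arkhipov and M. Kapranov, Toric arc schemes and quantum cohomology of toric varieties, arXiv:math/0410054.

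\bibitem{b} V. Batyrev, Stringy Hodge numbers of varieties with Gorenstein canonical singularities, in {\em Integrable systems and algebraic geometry (Kobe/Kyoto, 1997)}, 1--32, World Scientific, 1998.

\bibitem{bd} V. Batyrev and D. Dais, Strong McKay correspondence, string-theoretic Hodge numbers and mirror symmetry, {\em Topology} 35 (1996), 901--929.

\bibitem{bo} L. Borisov, On stringy cohomology spaces, {\em Duke Math. J.} 163 (2014), 1105--1126.

\bibitem{bm} L. Borisov and A. Mavlyutov, String cohomology of Calabi-Yau hypersurfaces via mirror symmetry, {\em Adv. Math.} 180 (2003), 355--390.

\bibitem{bu} N. Budur, Loops and mirrors, arXiv:2611.14110.

\bibitem{cmi} {\em Categorical motivic integration}, preprint, arXiv:2612.26371.

\bibitem{dflnu} T. de Fernex, E. Lupercio, T. Nevins, and B. Uribe, Stringy Chern classes of singular varieties, {\em Adv. Math.} 208 (2007), 597--621.

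\bibitem{dl} J. Denef and F. Loeser, Germs of arcs on singular algebraic varieties and motivic integration, {\em Invent. Math.} 135 (1999), 201--232.

\bibitem{dr} V. Drinfeld, Infinite-dimensional vector bundles in algebraic geometry: an introduction, in {\em The unity of mathematics}, 263--304, Birkh\"auser, 2006.

\bibitem{fv} E. Friedlander and V. Voevodsky, Bivariant cycle cohomology, in {\em Cycles, transfers, and motivic homology theories}, 138--187, Ann. of Math. Stud. 143, Princeton, 2000.

\bibitem{fu} W. Fulton, {\em Intersection theory}, second edition, Springer, 1998.

\bibitem{hsu} J. Huang, M. Satriano, and J. Usatine, A cohomological interpretation for stringy Hodge numbers, arXiv:2602.19344.

\bibitem{kv} M. Kapranov and E. Vasserot, Vertex algebras and the formal loop space, {\em Publ. Math. IH\'ES} 100 (2004), 209--269.

\bibitem{km} J. Koll\'ar and S. Mori, {\em Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

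\bibitem{mc} M. McLean, Birational Calabi-Yau manifolds have the same small quantum products, {\em Ann. of Math.} 191 (2020), 439--579.

\bibitem{mr} M. McLean and A. Ritter, The McKay correspondence for isolated singularities via Floer theory, {\em J. Differential Geom.} 124 (2023), 113--168.

\bibitem{ol} M. Olsson, Hom-stacks and restriction of scalars, {\em Duke Math. J.} 134 (2006), 139--164.

\bibitem{rg} M. Raynaud and L. Gruson, Crit\`eres de platitude et de projectivit\'e, {\em Invent. Math.} 13 (1971), 1--89.

\bibitem{su} M. Satriano and J. Usatine, A counter-example to Batyrev's conjecture on the non-negativity of stringy Hodge numbers, arXiv:2607.19184.

\bibitem{sv} A. Suslin and V. Voevodsky, Relative cycles and Chow sheaves, in {\em Cycles, transfers, and motivic homology theories}, 10--86, Ann. of Math. Stud. 143, Princeton, 2000.

\bibitem{ts} H.-H. Tseng, Chern classes of Deligne-Mumford stacks and their coarse moduli spaces, {\em Amer. J. Math.} 133 (2011), 29--38.

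\bibitem{tu} S. Tubach, On the Nori and Hodge realisations of Voevodsky motives, {\em Compos. Math.} 161 (2025).

\bibitem{v} V. Voevodsky, Triangulated categories of motives over a field, in {\em Cycles, transfers, and motivic homology theories}, 188--238, Ann. of Math. Stud. 143, Princeton, 2000.

\bibitem{ya} T. Yasuda, Motivic integration over Deligne-Mumford stacks, {\em Adv. Math.} 207 (2006), 707--761.
\end{thebibliography}
\end{document}
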